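\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,booktabs,enumerate}
\usepackage[margin=0.95in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{deftn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}\newcommand{\sA}{\mathscr A}\newcommand{\cE}{\mathcal E}
\newcommand{\mf}{\mathfrak}\newcommand{\De}{\Delta}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\OO}{O}\DeclareMathOperator{\LG}{LG}\DeclareMathOperator{\Ind}{Ind}
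\DeclareMathOperator{\Eis}{Eis}\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{The rational cohomology of $\cA_g$ up to genus eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cA_g$ be the moduli space of principally polarized abelian varieties of dimension $g$. Its Betti numbers were known for $g\le3$, and we compute them for $4\le g\le 8$. Franke described the contribution of the trivial representation to the cohomology of an arithmetic group in terms of compact dual symmetric spaces. We obtain a similar description for every automorphic representation that contributes in this range.
\end{abstract}

\maketitle

\section{Introduction}

We write $\cA_g$ for the moduli stack of complex principally polarized abelian varieties of dimension $g$. It is the quotient of the Siegel upper half space by $\Sp_{2g}(\Z)$, and has the same rational cohomology as this group. The Chern classes $\lambda_i$ of the Hodge bundle generate a subring of dimension $2^{g-1}$, the \emph{tautological ring}. For $g\le2$ there are no other classes, and for $g=3$ Hain found exactly one more \cite{Hain}. We determine the Betti numbers $b_q=\dim H^q(\cA_g;\Q)$ in the next five cases.

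\begin{mainthm}\label{thm:A}
For $4\le g\le8$, the non-zero Betti numbers of $\cA_g$ are those in Table \ref{tab:betti}.
\end{mainthm}

\begin{table}[h]
\centering\small
\caption{The Betti numbers of $\cA_g$.}\label{tab:betti}
\begin{tabular}{cll}
\toprule
$g$ & $b_0,b_2,b_4,\ldots,b_{g(g-1)}$ & odd degrees\\ \midrule
4 & $1,1,1,2,1,1,2$ & none\\[2pt]
5 & $1,1,1,2,2,2,2,2,1,2,3$ & $b_{15}=1$\\[2pt]
6 & $1,1,1,2,2,4,4,4,5,4,4,4,3,2,2,4$ & $b_{25}=1$\\[2pt]
7 & $1,1,1,2,2,3,4,4,4,6,7,12,13,11,15,$ & $b_{23},b_{25},\ldots,b_{37}=$\\
  & $6,5,4,6,2,3,5$ & $1,1,1,2,1,2,3,2$\\[2pt]
8 & $1,1,1,2,2,3,4,6,6,7,9,9,13,14,17,$ & $b_{33},b_{35},\ldots,b_{51}=$\\
  & $22,22,20,22,16,8,10,10,5,4,5,3,4,7$ & $2,3,7,9,7,10,3,4,2,6$\\
\bottomrule
\end{tabular}
\end{table}

To our knowledge each row is new. Hulek and Tommasi detected a non-tautological class in $H^{12}(\cA_4;\Q)$ \cite{HT12}. Ta\"ibi computed Euler characteristics, as well as the intersection cohomology of the Satake compactification; see his appendix to the survey \cite{HT18}, and also \cite{CPT}. The top weight part of the cohomology is known for $g\le7$ \cite{BBCMMW}. Lower bounds come from the Hopf algebra of Brown--Chan--Galatius--Payne \cite{BCGP} and from the recent work of Pal and Payne \cite{PP}, who also give conjectural descriptions of the mixed Hodge structures for $g=4,5$. We do not determine these Hodge structures.

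The answer is easier to read with compact supports. Put
\[P_g=\sum_k\dim H^k_c(\cA_g;\Q)\,t^k=\sum_q b_q\,t^{g(g+1)-q},\]
and define polynomials $Q_0,\ldots,Q_8$ by
\begin{equation}\label{eqn:Q}
\sum_{g}Q_g\,x^g\equiv\frac{\sum_{j\ge0}t^{2j}\prod_{0<i<j}(1+t^{2i})\,x^j}{1-t^6x^3-t^{10}(1+t^5)x^5-t^{14}(1+t^5)(1+t^9)x^7}\pmod{x^9}.
\end{equation}
Theorem \ref{thm:A} is obtained by expanding the following formulas.

\begin{mainthm}\label{thm:B}
We have $P_g=Q_g$ for $g\le5$, and
\begin{align*}
P_6&=Q_6+t^{12}Q_4,\\
P_7&=Q_7+t^{13}Q_4+(t^{14}+5t^{22}+t^{24}+t^{26})Q_3,\\
P_8&=Q_8+t^{16}Q_6+t^{28}Q_4+(t^{15}+5t^{23}+t^{25}+t^{27})Q_3\\
&\qquad+(t^{21}+6t^{30}+4t^{32}+t^{33}+5t^{34}+5t^{36}+4t^{38}+t^{40}+t^{42})Q_2.
\end{align*}
\end{mainthm}

Our starting point is the way Giansiracusa, Kupers and Tshishiku \cite{GKT} use Franke's work \cite{Fr08}: one decides which classes on the compact dual survive in an arithmetic group by restricting them to the compact duals of Levi subgroups. For $\Sp_{2g}(\Z)$ this gives the tautological ring. Franke arranges these restriction maps into a complex, which accounts for the term $Q_g$. The other terms come from the cusp forms of weights $12$ and $16$. We show that they too are computed by complexes of compact duals, now those of the groups $L$ in the Vogan--Zuckerman classification. Deng has recently combined Franke's complex, constant terms and the Chenevier--Lannes classification to prove a vanishing theorem for $\SL_n(\Z)$ \cite{Deng}. We use the same ingredients, but need the differentials exactly.

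We rely on Arthur's classification \cite{Arthur}; for the results it left pending, see \cite{AGIKMS,HD}.

\section{Results of Franke and Arthur}\label{sec:franke}

In this section we recall how the cohomology of $\cA_g$ is built from discrete automorphic representations, and list the ones that occur. From now on $g\le8$. Set $G=\Sp_{2g}$, $K=\U(g)$, $\rho=(g,\ldots,1)$ and $\nu=|\det|$. All automorphic representations have level one, and we identify them with their Harish-Chandra modules of vectors fixed by the $\widehat\Z$-points. Parabolic induction is normalized. Let $\sA$ be the $(\mf g,K)$-module of level one automorphic forms on $G$ with generalized infinitesimal character $\rho$.

A \emph{discrete datum} is a representation $\Pi=\Pi_1\otimes\cdots\otimes\Pi_k\otimes\Pi_0$ of a Levi subgroup $M=\GL_{n_1}\times\cdots\times\GL_{n_k}\times\Sp_{2n_0}$, with infinitesimal character conjugate to $\rho$, of the following kind. The factor $\Pi_0$ is in the discrete spectrum, and each \emph{block} $\Pi_i$, $i\ge1$, is the twist by $\nu^{c_i}$, $c_i\ge0$, of a representation in the discrete spectrum with trivial central character. Data that differ in the order of the blocks are identified. Choose an order with $c_1\ge\cdots\ge c_k$ and put
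\[V(\Pi)=\Ind_P^G\big(\Pi\otimes\C[\mf a_M]\big).\]
An element $v\in V(\Pi)$ has an Eisenstein series $\Eis(v,z)$, meromorphic in $z\in\mf a_{M,\C}^*$; the polynomial factor accounts for derivatives in $z$. Restrict it to a generic line through the origin, and let $\cE(v)\in\sA$ be the Laurent coefficient of order zero.

\begin{thm}[Franke {\cite[Theorems 14 and 18]{Fr98}}]\label{thm:franke}
We have $H^*(\cA_g;\C)\cong H^*(\mf g,K;\sA)$. The space $\sA$ is spanned by the forms $\cE(v)$, where $v\in V(\Pi)$ and $\Pi$ ranges over the discrete data.
\end{thm}

The second statement is part of Franke's description of the graded pieces of his filtration. It holds equally for a Levi subgroup of $G$.

Let $\De$ and $\De'$ be the unitary cuspidal representations of $\GL_2$ of weights $12$ and $16$. We write
\[\De_1=\De\nu^{1/2},\qquad\De_2=\De\nu^{3/2},\qquad\De_3=\De\nu^{5/2},\qquad\De'_1=\De'\nu^{1/2}.\]
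Their infinitesimal characters are $(6,-5)$, $(7,-4)$, $(8,-3)$ and $(8,-7)$. Below, $A_{\mf q}(\lambda)$ denotes a Vogan--Zuckerman module \cite{VZ}, and $L$ the Levi subgroup attached to $\mf q$.

\begin{thm}\label{thm:list}
Let $\Pi$ be a discrete datum.
\begin{enumerate}[(a)]
\item Each block is either a character whose infinitesimal character is an interval of positive integers, or a \emph{Speh block}: $\De_1'$, or the Langlands quotient of $\De_{i+m-1}\times\cdots\times\De_i$. At infinity, a Speh block on $\GL_{2m}$ is an $A_{\mf q}(\lambda)$ with $L=\GL_m(\C)$.
\item The Arthur parameter of $\Pi_0$ is $\De[d]\boxplus\De'[d']\boxplus[2j+1]$, with $d\in\{0,2,4,6\}$ and $d'\in\{0,2\}$. Such a parameter, if its infinitesimal character is regular, gives one discrete representation for each $0\le p\le d$ with $p\equiv d/2 \pmod 2$, and no others. It has multiplicity one, and at infinity it is an $A_{\mf q}(\lambda)$ with
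\[L=\U(p,d-p)\times\U(d'/2,d'/2)\times\Sp_{2j}(\R).\]
\end{enumerate}
\end{thm}

\begin{proof}
The only algebraic cuspidal representations of a group $\mathrm{PGL}_m$ of level one and motivic weight $\le16$ are $1$, $\De$ and $\De'$ \cite[Theorem F]{CL}. By purity \cite[Lemme 4.9]{Clozel} this applies to all cuspidal representations underlying the blocks. The entries of the infinitesimal character of $\Pi$ have distinct non-zero absolute values, so (a) follows from the classification of the discrete spectrum of $\GL_n$ \cite{MW89} and from \cite{Speh83}.

The same list gives the parameters in (b). The rest is Arthur's multiplicity formula \cite[Theorem 1.5.2]{Arthur}, with the real packets identified in \cite{AMR}; see \cite[\S4.2]{Taibi} and \cite{MR} for its explicit form. Arthur's sign character is trivial, because $\De$ and $\De'$ have root number $1$. A factor $\U(p,q)$ of $L$ contributes the sign $(-1)^{(p-q)/2}$ to the corresponding generator of the component group.
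\end{proof}

For the parameter $\De[4]\boxplus[1]$ and $p=0,4$, the group $L$ is compact. These two representations $J^\pm$ of $\Sp_8$ are thus discrete series at infinity, and so are cuspidal \cite{Wallach}. They correspond to the Schottky form and its conjugate.

\begin{deftn}
The \emph{footprints} of $\De_1,\De_2,\De_3,\De_1',J^\pm$ are $\{5,6\}$, $\{4,7\}$, $\{3,8\}$, $\{7,8\}$, $\{4,5,6,7\}$. A \emph{support} $\phi$ consists of some of these representations, with disjoint footprints in $\{1,\ldots,g\}$, together with the characters $\nu^a$ for the remaining $a\in\{1,\ldots,g\}$. Its members other than $J^\pm$ are its \emph{letters}. If $h$ is maximal with $\nu^1,\ldots,\nu^h\in\phi$, we call these characters \emph{inner} and the other characters \emph{outer}.
\end{deftn}

Ordering the letters by decreasing exponent, a support gives a cuspidal representation $\sigma$ of a Levi subgroup. The forms with this cuspidal support are a direct summand $\sA_\phi$ of $\sA$, and a form is determined by the cuspidal components of its constant terms \cite[III.2.6, I.3.7]{MW95}.

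\section{Residues of Eisenstein series}\label{sec:residues}

Fix a support $\phi$. We make a graph whose vertices are the letters and a base vertex. Letters $s$ and $s\nu$ are joined by an edge. The base vertex is joined to $\nu^1$, $\De_1$ and $\De_1'$ when these are present, and to $\De_3$ when $J^\pm$ is present. This graph is a forest; let $\Sigma$ be its set of edges. Twist each letter $s$ by $\nu^{z_s}$. Each edge then determines a positive root, proportional to $z_{s\nu}-z_s$ in the first case and to $z_s$ in the second.

The intertwining operators for $\sigma$ are products of rank one operators $M_\alpha(z)$, indexed by reduced positive roots.

\begin{lem}\label{lem:rankone}
\begin{enumerate}[(a)]
\item At $z=0$ the operator $M_\alpha$ has a simple pole if $\alpha\in\Sigma$, and is holomorphic otherwise. Unless $\alpha$ interchanges $\De_1$ and $\De_1'$, its leading term is a non-zero multiple of the archimedean intertwining integral.
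\item If $\alpha$ interchanges $\De_1$ and $\De_1'$, or an inner character and a letter on $\GL_2$, then $M_\alpha(0)$ is invertible.
\end{enumerate}
\end{lem}

\begin{proof}
The interchange of $\De_1$ and $\De_1'$ is on the unitary axis, where $M_\alpha$ is holomorphic and unitary \cite[IV.3.12]{MW95}. The other roots are strictly positive on the exponent of $\sigma$. As $\sigma$ is essentially tempered at infinity, the archimedean integral converges and is non-zero.

By the Gindikin--Karpelevich formula, the finite places contribute a product of ratios $L(s)/L(s+1)$. Here $L(s)$ is one of $\zeta(s)$, $L(s,\De\times\De)$, $L(s,\De\times\De')$ at an integer $s\ge1$, or one of $L(s,\De)$, $L(s,\De')$ at a half-integer $s\ge-\frac12$. For roots involving $J^\pm$ this follows from its parameter. None of these values is zero. For $s\ge1$ this is standard. For $s=\frac12$ it holds because the cusp forms of weights $12$ and $16$ are positive on the imaginary axis, and for $s=-\frac12$ it follows from the functional equation. The only poles are those of $\zeta(s)$ and $L(s,\De\times\De)$ at $s=1$. One of them occurs, once, exactly when $\alpha$ is an edge. This proves (a).

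If $\nu^a$ is inner, then $a$ lies strictly between the two entries of the infinitesimal character of any letter on $\GL_2$. The representation of $\GL_3(\R)$ induced from these two letters is therefore irreducible \cite{Speh81}, and (b) follows.
\end{proof}

We call the operators in (b), and their inverses, \emph{exchanges}. By the functional equation, reordering letters by exchanges does not affect the poles and residues of Eisenstein series.

A subset $D\subset\Sigma$ determines a Levi subgroup $M_D$. The component of the base vertex in the graph with edges $D$ gives the symplectic factor, and each other component gives a general linear factor. We put the outer characters first, then the letters on $\GL_2$, then the inner characters, and finally the symplectic factor; within each group the exponents decrease. This differs from the order by decreasing exponents only by exchanges. The edges which are roots of $M_D$ are exactly those in $D$.

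\begin{lem}\label{lem:residue}
The iterated residue along $D$ of the Eisenstein series on $M_D$ induced from $\sigma$ is a discrete datum $\Pi_D$. Every discrete datum arises from a unique pair $(\phi,D)$. If the symplectic factor contains $j$ characters and $n$ of the letters $\De_i$, then its group $L$ is the product of $\Sp_{2j}(\R)$ with
\begin{itemize}
\item $\U(n,n)$, or one of $\U(n+4,n)$, $\U(n,n+4)$ if $J^\pm\in\phi$, and
\item $\U(1,1)$, if it contains $\De_1'$.
\end{itemize}
\end{lem}

\begin{proof}
An Eisenstein series has the same poles as its constant terms \cite[I.4.10]{MW95}. By Lemma \ref{lem:rankone} it becomes holomorphic at the origin after multiplication by the linear forms in $D$. The constant terms of the resulting value involve only Weyl elements that make every root in $D$ negative. Modulo the center of $M_D$, the roots in $D$ are a basis, and the exponent of $\sigma$ is a combination of them with positive coefficients. So the residue is square-integrable modulo the center, by Langlands' criterion \cite[I.4.11]{MW95}. It is non-zero, since the longest Weyl element contributes a non-zero multiple of the long archimedean intertwining operator. A non-zero semisimple quotient of a standard module is its Langlands quotient, so we obtain a discrete datum.

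Its Satake parameters determine the blocks and the Arthur parameter in Theorem \ref{thm:list}. By \cite[Theorem 6.16]{VZ}, the real rank of $L$ is the split rank of the Langlands parameter of $A_{\mf q}(\lambda)$, which is the number of letters in the symplectic factor. This determines $p$ up to $p\leftrightarrow d-p$, and $J^+$ and $J^-$ give different representations. Comparing with Theorem \ref{thm:list}, each discrete datum is obtained exactly once.
\end{proof}

In particular $\sA=\bigoplus_\phi\sA_\phi$. Write $V_D=V(\Pi_D)$; using exchanges, we may list its blocks in the order chosen for $M_D$. The cuspidal components $f_w$ of a form $f\in\sA_\phi$ are indexed by the signed permutations $w$ of the letters, and the representations $w\sigma$ are pairwise distinct. Let $D(w)$ be the set of edges made negative by $w$. Define submodules
\[\sA^p_\phi=\{f\in\sA_\phi\mid f_w=0\text{ whenever }|D(w)|<p\}.\]
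Let $c_D(f)$ be the part of the constant term along $M_D$ in which each factor has the cuspidal support of the corresponding factor of $\Pi_D$.

\begin{prop}\label{prop:filtration}
The maps $c_D$ induce an isomorphism $\sA_\phi^p/\sA_\phi^{p+1}\cong\bigoplus_{|D|=p}V_D$.
\end{prop}

\begin{proof}
The cuspidal components of $\Eis(v,z)$ are obtained by applying intertwining operators, indexed by minimal coset representatives, to those of $v$ \cite[II.1.7]{MW95}, \cite[\S6]{BL}. These representatives preserve the signs of the roots of $M_D$. So for $v\in V_D$ we have $\cE(v)_w=0$ unless $D(w)\supset D$. On the other hand, $c_D$ only involves those $w$ with $D(w)\subset D$. Hence $c_D$ kills $\cE(V_{D'})$ unless $D'\subset D$. Since the letters are distinct, a single coset contributes to $c_D(\cE(v))$ for $v\in V_D$, and the result is $v$ with its blocks reordered by exchanges.

By Theorem \ref{thm:franke}, any $f\in\sA_\phi$ is a sum $\sum_D\cE(v_D)$. If $D$ is minimal with $v_D\ne0$, then $c_D(f)\neq0$ recovers $v_D$, and $f_w\neq0$ for some $w$ with $D(w)=D$. Thus $\sA_\phi^p=\bigoplus_{|D|\ge p}\cE(V_D)$ as a vector space, and the proposition follows.
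\end{proof}

\section{Complexes of compact duals}\label{sec:complex}

We say that a class in $H^q(\mf g,K;-)$ has \emph{codegree} $g(g+1)-q$. Let $C_D$ be the dual of $H^*(\mf g,K;V_D)$, graded by codegree, and let $k$ be the number of blocks of $\Pi_D$. Proposition \ref{prop:filtration} gives a spectral sequence
\begin{equation}\label{eqn:ss}
E_1=\bigoplus_{D\subset\Sigma}C_D\Longrightarrow H^*(\mf g,K;\sA_\phi)^\vee,
\end{equation}
in which $d_r$ raises the codegree by $1$ and $k$ by $r$. In this section we identify $(E_1,d_1)$.

\subsection{The terms}
Let $\mf s$ denote the Cartan complement, and let $\mf q=\mf l+\mf u$. If $F$ is the finite-dimensional representation with the infinitesimal character of $A_{\mf q}(\lambda)$, then the cohomology of $A_{\mf q}(\lambda)\otimes F^\vee$ is $H^*(X_L)$, shifted up by $\dim(\mf u\cap\mf s)$ \cite[Theorem 5.5]{VZ}. Here $X_L$ is the compact dual of $L$, taken modulo the split center. For $\Sp_{2j}(\R)$, $\U(p,q)$ and $\GL_m(\C)$ it is the Lagrangian Grassmannian $\LG_j$, the Grassmannian of $p$-planes in $\C^{p+q}$, and $\SU(m)$. We have $H^*(\SU(m))=\Lambda(\gamma_2,\ldots,\gamma_m)$ with $|\gamma_i|=2i-1$.

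The parts of $H^*(\SU(m)/\SO(m))$ on which $\OO(m)$ acts trivially and by the determinant are
\[B_m=\Lambda(\beta_i\mid 3\le i\le m,\ i\text{ odd}),\qquad B_m^-=\begin{cases}e_mB_m&m\text{ even},\\0&m\text{ odd},\end{cases}\]
where $|\beta_i|=2i-1$ and $e_m$ is the Euler class.

Let $\mu_D$ be the infinitesimal character of $\Pi_D$, written factor by factor, decreasing in each factor and positive in the last. Let $\ell_D$ be the number of positive roots of $G$ that are negative on $\mu_D$. We apply Poincar\'e duality, and then Shapiro's lemma and Kostant's theorem to $\Ind(\Pi_D^\vee)$, as in \cite[III.3.3]{BW}. The Kostant representation that contributes has highest weight $\mu_D-\rho$ and lies in degree $\ell_D$. The factor $\C[\mf a_M]$ of $V_D$ retains only the top exterior power of $\mf a_M^*$, which has degree $k$. So $C_D$ is the tensor product of the following spaces, shifted up by $\ell_D+k$:
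\begin{itemize}
\item for a character of $\GL_m$, the space $B_m$ or $B_m^-$, according as the entries of $\mu_D-\rho$ on this block are even or odd;
\item for a Speh block on $\GL_{2m}$, the space $H^*(\SU(m))$ shifted by $m(m+1)/2$;
\item for the symplectic factor, the space $H^*(X_L)$ shifted by $\dim(\mf u\cap\mf s)$.
\end{itemize}
On a block of inner characters, $\rho-\mu_D$ is the total size of the footprints in the symplectic factor. This is even, so such blocks always give $B_m$.

\subsection{The first differential}
Removing an edge from $D$ splits one factor of $M_D$ in two, and gives an inclusion of compact duals. Under the resulting restriction map the classes $\beta_i$ and $\gamma_i$ are primitive, and $e_m$ is multiplicative. Chern classes of the tautological bundles restrict trivially to $\SU(m)/\SO(m)$ and $\SU(m)$, and restrict to Chern classes on the smaller Grassmannian.

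\begin{prop}\label{prop:d1}
The differential $d_1$ is a sum of maps $C_D\to C_{D\setminus e}$ for $e\in D$. Each is the restriction map, followed by an automorphism which multiplies each monomial in the generators $\beta_i,\gamma_i$ of the blocks by a non-zero scalar.
\end{prop}

We need a local statement first. Let $\pi=A_{\mf q}(\lambda)$ be a representation of $\Sp_{2n}(\R)$ or $\GL_n(\R)/\R_{>0}$, and let $MAN$ be a parabolic subgroup with $A\subset L$. Let $\chi$ be minus the half-sum of the roots of $\mf a$ in $\mf n\cap\mf l$. The Langlands parameters in \cite[Theorem 6.16]{VZ} give an embedding $\iota\colon\pi\to\Ind(\pi'\otimes\chi)$, where $\pi'=A_{\mf q\cap\mf m}(\lambda')$. Up to the same shift, the source has cohomology $H^*(X_L)$ and the target has cohomology $H^*(X_{L\cap M})\otimes\Lambda^*\mf a^*$.

\begin{lem}\label{lem:restriction}
The component of $\iota_*$ in $\Lambda^0\mf a^*$ is a non-zero multiple of the restriction map $H^*(X_L)\to H^*(X_{L\cap M})$.
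\end{lem}

For classes of lowest degree, non-vanishing statements of this kind are due to Borel--Wallach \cite[Chapter V]{BW} and Rohlfs--Speh \cite{RS}.

\begin{proof}
For a character $\pi$, the map is restriction of invariant forms by definition. In general write $K$ and $K_M$ for the maximal compact subgroups, and let $x\in i\mf k$ define $\mf q$. It centralizes $A$, so it lies in $\mf m$. Let $\xi$ and $\epsilon$ span the lines $\Lambda^{\rm top}(\mf u\cap\mf s)$ and $F^{\mf u}$. The top eigenspace of $x$ in $\Lambda^*\mf s\otimes F$ is $\xi\wedge\Lambda^*(\mf l\cap\mf s)\otimes\epsilon$; let $b$ be its eigenvalue.

We use the following facts from \cite[\S3, \S5]{VZ}. Every $K$-type of $\pi$ has an eigenvalue $\ge b$ for $x$. On the lowest $K$-type $\tau$ the top eigenvalue is $b$, with eigenspace a line $\C v$. The cohomology of $\pi\otimes F^\vee$ is $\Hom_K(\Lambda^*\mf s\otimes F,\tau)$. Finally, a class $\omega$ corresponds to the invariant form $\eta\in H^*(X_L)$ given by
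\[\omega(\xi\wedge y\otimes\epsilon)=\eta(y)\,v,\qquad y\in\Lambda^*(\mf l\cap\mf s).\]

By Frobenius reciprocity, $\iota$ is given by a map $r\colon\pi\to\pi'$. Under Shapiro's isomorphism, $\iota_*\omega$ is $r\circ\omega$, where $\mf s$ is identified with $(\mf m\cap\mf s)\oplus\mf a\oplus\mf n$. This identification respects the eigenspaces of $x$. Hence $\xi=\xi_M\wedge\xi_N$, with factors spanning the top exterior powers of $\mf u\cap\mf m\cap\mf s$ and $\mf u\cap\mf n$.

Choose a Borel subalgebra $\mf b\subset\mf q$ containing $x$ and $\mf a$, with $\mf b\cap\mf n=\mf u\cap\mf n$. By Kostant's theorem, $\xi_N\otimes\epsilon$ is a cycle which is the highest weight vector of an irreducible summand $F'$ of $H_*(\mf n;F)$. After the usual normalization, $F'$ has infinitesimal character $\lambda+\rho_{\mf b}$. This is the infinitesimal character of $\pi'\otimes\chi$, so $F'$ is the summand which contributes. The invariant form on $X_{L\cap M}$ attached to $\iota_*\omega$ is therefore read off from
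\[r\,\omega(\xi_M\wedge y\wedge\xi_N\otimes\epsilon)=\pm\,\eta(y)\,r(v),\qquad y\in\Lambda^*(\mf l\cap\mf m\cap\mf s),\]
where the sign depends only on how the factors are ordered.

It remains to see that $r(v)\ne0$. Since $\iota$ is injective, $r(\tau)$ is a non-zero $K_M$-submodule of $\pi'$. The analogue of $b$ for $\pi'$ is the eigenvalue of $\xi_M\otimes(\xi_N\otimes\epsilon)$, which is again $b$. So $r(\tau)$ contains an eigenvector with eigenvalue $\ge b$, and this can only come from $v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:d1}]
The map $c_D$ is defined on all of $\sA_\phi$, and takes values in a module induced from automorphic forms on $M_D$. These forms have a filtration as in Proposition \ref{prop:filtration}, indexed by the subsets of $D$, and $c_D$ respects the filtrations. On graded pieces it kills $V_{D'}$ unless $D'\subset D$, in which case it is a composite of exchanges. So $d_1$ only has components with $D'=D\setminus e$. Up to exchanges, such a component is induced from the factor of $M_D$ that is split by removing $e$.

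Consider this factor modulo its center. Let $\pi$ be the corresponding factor of $\Pi_D$, and let $I$ be the representation induced from the corresponding part of $\Pi_{D'}$, along a maximal parabolic subgroup $MAN$. The Eisenstein series for $I$ is an iterated residue of the one in Lemma \ref{lem:residue}. It therefore has a simple pole, whose residue is a surjection $I\to\pi$. Let $H$ be a coordinate on $\mf a$. The map $vH^i\mapsto\partial_z^i\big(z\Eis(v,z)\big)|_{z=0}$ is equivariant, and its constant term along $MAN$ has $I[H]$-component $d/dH$. Thus the extension of $I[H]$ by $\pi$ in the filtration is the pushout of
\[0\longrightarrow I\longrightarrow I[H]\xrightarrow{\ d/dH\ }I[H]\longrightarrow0\]
along the residue. The connecting map of this sequence identifies the cohomology of $I[H]$ with the $\Lambda^1\mf a^*$-part of the cohomology of $I$. Dualizing, we obtain the $\Lambda^0\mf a^*$-component of the map induced by $\pi^\vee\to I^\vee$. By Lemma \ref{lem:residue} and \cite[Theorem 6.16]{VZ} this is an embedding of the kind in Lemma \ref{lem:restriction}, so we get a non-zero multiple of restriction.

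Finally, an exchange of two blocks acts only on their two tensor factors, and preserves the degree. If a Speh block has two letters then $h\le3$, and if it has three then $h=2$. One checks that the tensor product of the two factors therefore has dimension at most one in each degree. So an exchange rescales monomials.
\end{proof}

\section{Connected supports}\label{sec:connected}

Suppose that the graph of $\phi$ is connected. Deleting the base vertex leaves a union of paths, which we call \emph{chains}. For the chain of characters, let $B_m$ be as above and $X_j=\LG_j$. For any other chain, let $B_m=H^*(\SU(m))$, and let $X_j$ be the Grassmannian of $j$-planes in $\C^{2j}$, or in $\C^{2j+4}$ if $J^\pm\in\phi$.

A choice of edges cuts a chain of length $n$ into parts $m_1+\cdots+m_k+j=n$, where the last part may be empty and is attached to the base vertex. The space $C_D$ is the tensor product over all chains of
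\[B_{m_1}[-1]\otimes\cdots\otimes B_{m_k}[-1]\otimes H^*(X_j),\]
shifted up by $R=\binom{g+1}2-\dim_\C X_L$, where $L$ belongs to $\Pi_\Sigma$. Here $[-1]$ raises degrees by one. The value of the shift is clear for $D=\Sigma$, and follows for all $D$ because $d_1$ raises the codegree by one and is non-zero on the unit classes.

The maps $B_m\to B_{m-1}$ and $H^*(X_j)\to H^*(X_{j-1})$ are surjective. Call their kernels $Z_m$ and $Y_j$, and put $Y_0=\C$. Thus $Z_m$ is the ideal generated by $\beta_m$ or $\gamma_m$, and is zero for a chain of characters if $m$ is even. To a chain of length $n$ we attach the graded vector space
\[W=\bigoplus_{\substack{m_1+\cdots+m_k+j=n\\ m_i\ge2}}Z_{m_1}[-1]\otimes\cdots\otimes Z_{m_k}[-1]\otimes Y_j.\]

\begin{prop}\label{prop:connected}
For a connected support, the spectral sequence \eqref{eqn:ss} degenerates at $E_2$. This page is the tensor product of the spaces $W$ for its chains, shifted up by $R$.
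\end{prop}

\begin{proof}
Pick a chain, and let $e$ be its edge farthest from the base vertex. By Proposition \ref{prop:d1}, all the maps $C_D\to C_{D\setminus e}$ are surjective. So $(E_1,d_1)$ is quasi-isomorphic to the subcomplex formed by their kernels. In this subcomplex the first factor of the chain is some $Z_m$ with $m\ge2$, or is $Y_n$. Filter by the size of this factor. Each graded piece is $Z_m[-1]$ or $Y_n$ tensored with a complex of the same kind, in which the chain has been shortened by $m$ or removed. The rescaling of monomials affects neither the surjectivity nor the kernels. Repeating this for all chains, we compute $E_2$ by a finite sequence of spectral sequences, starting from the stated tensor product.

Their differentials raise $k$ by exactly one. They preserve the number of occurrences of each $\beta_i$ and $\gamma_i$, as well as the degree of the class in $H^*(X_L)$. For $g\le8$ these invariants determine $k$, so the differentials vanish. Indeed, the occurrences alone determine $k$, except that in a chain of eight characters $\beta_3\beta_5$ occurs in $Z_5\otimes Y_3$ and in the products of $Z_3$, $Z_5$ and $Y_0$. These are distinguished by the degree of the last factor.

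On $E_2$ we have $k\le2$, so only $d_2$ from $k=0$ to $k=2$ remains. The classes with $k=0$ have even codegree. If $\phi$ does not consist of characters only, then a class with $k=2$ has blocks $\beta_3\otimes\beta_3$ or $\gamma_2\otimes\beta_3$. It too has even codegree, so $d_2=0$.

If $\phi$ consists of characters, then the smallest step of the filtration is the space of constant functions. So the part of $E_\infty$ with $k=0$ is dual to the image of the Matsushima homomorphism $H^*(\LG_g)\to H^*(\cA_g;\C)$. This image is the tautological ring, which has dimension $2^{g-1}$ \cite[\S4.2.1]{GKT}. As $\dim Y_g=2^{g-1}$, again $d_2=0$.
\end{proof}

For a chain of characters, $Y_j$ has Poincar\'e polynomial $t^{2j}\prod_{0<i<j}(1+t^{2i})$. The spaces $Z_3[-1]$, $Z_5[-1]$, $Z_7[-1]$ give the three terms in the denominator of \eqref{eqn:Q}. So for a chain of $h$ characters, $W$ has Poincar\'e polynomial $Q_h$. For the other chains, the Betti numbers of Grassmannians give:
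\begin{align*}
\De_1\text{ or }\De_1'&:\quad t^2,\\
\De_1,\De_2&:\quad 3t^4+t^6+t^8,\\
\De_1,\De_2,\De_3&:\quad W_3=4t^6+2t^8+t^9+3t^{10}+3t^{12}+2t^{14}+t^{16}+t^{18},\\
\De_3\text{ in the presence of }J^\pm&:\quad W_J=t^2+t^4+t^6+t^8+t^{10}.
\end{align*}
Table \ref{tab:connected} lists all connected supports.

\begin{table}[h]
\centering
\caption{The contributions of the connected supports to $P_g$. A row with $J^\pm$ stands for two supports, each with the given contribution.}\label{tab:connected}
\begin{tabular}{cllcl}
\toprule
$g$ & non-characters in $\phi$ & $L$ & $R$ & contribution\\ \midrule
any & none & $\Sp_{2g}(\R)$ & $0$ & $Q_g$\\
6 & $\De_1$ & $\U(1,1)\times\Sp_8(\R)$ & $10$ & $t^{12}Q_4$\\
7 & $\De_1,\De_2$ & $\U(2,2)\times\Sp_6(\R)$ & $18$ & $(3t^{22}+t^{24}+t^{26})Q_3$\\
7 & $J^\pm$ & $\U(4)\times\Sp_6(\R)$ & $22$ & $t^{22}Q_3$\\
8 & $\De_1'$ & $\U(1,1)\times\Sp_{12}(\R)$ & $14$ & $t^{16}Q_6$\\
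8 & $\De_1,\De_1'$ & $\U(1,1)^2\times\Sp_8(\R)$ & $24$ & $t^{28}Q_4$\\
8 & $\De_1,\De_2,\De_3$ & $\U(3,3)\times\Sp_4(\R)$ & $24$ & $t^{24}W_3Q_2$\\
8 & $\De_3,J^\pm$ & $\U(5,1)\times\Sp_4(\R)$ & $28$ & $t^{28}W_JQ_2$\\
\bottomrule
\end{tabular}
\end{table}

\begin{example}
For $g=4$ there is one support, and $W=Y_4\oplus(Z_3[-1]\otimes Y_1)$. The first summand is dual to the tautological ring. The second is spanned by $\beta_3\otimes\lambda_1$, which has codegree $6+2=8$. So $H^*(\cA_4;\Q)$ consists of the tautological ring and one more class, in degree $12$.
\end{example}

\section{Betti numbers}

We now treat the remaining supports and add up the contributions.

\begin{proof}[Proof of Theorem \ref{thm:B}]
For $g\le6$ all supports are connected. We name a support by its members that are not characters. The disconnected ones are $\{\De_1\}$ and $\{\De_2\}$ for $g=7$, and
\[\{\De_1\},\ \{\De_2\},\ \{\De_3\},\ \{\De_1,\De_2\},\ \{\De_1,\De_3\},\ \{\De_2,\De_3\},\ \{J^\pm\}\]
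for $g=8$.

First take $\{\De_2\}$ with $g=7$. The outer characters are $\nu^6,\nu^5$, and $\mu_D-\rho$ is odd on them. As $B_1^-=0$, only those $D$ which join them contribute, with factor $B_2^-=\C e_2$. We have $\mu_\Sigma=(6,5,7,-4,3,2,1)$, so $\ell_\Sigma=9$ and $k=2$. Including the shift by $1$ for $\De_2$ and the degree of $e_2$, we get the complex of a chain of three characters, shifted by $14$. Its homology is $t^{14}Q_3$ by the cancellation in Proposition \ref{prop:connected}. This lies in even codegrees, so there are no further differentials.

Next take $\{\De_3\}$ with $g=8$. The outer characters are $\nu^7,\ldots,\nu^4$, and $\mu_D-\rho$ is again odd on them. They contribute $B_4^-\to B_2^-\otimes B_2^-$, which is surjective with kernel spanned by $e_4\beta_3$, of degree $9$. Here $\mu_\Sigma=(7,6,5,4,8,-3,2,1)$, so $\ell_\Sigma=9$ and $k=2$. The total shift is $9+2+1+9=21$, and we obtain $t^{21}Q_2$. This lies in odd codegrees, so there are no further differentials.

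Three supports with $g=8$ contribute nothing. For $\{\De_1,\De_3\}$, the character $\nu^7$ is always a block and gives $B_1^-=0$. For $\{\De_1\}$ and $\{\De_2,\De_3\}$ there are two adjacent outer characters, on which $\mu_D-\rho$ is even. Removing the edge between them gives the isomorphism $B_2\to B_1\otimes B_1$, so $E_2=0$.

Each of the other supports is obtained from one in genus $g-1$ by adding $\nu^g$ as an isolated vertex. This adds a block with factor $B_1=\C$ and does not change $\ell_D$. So $E_1$ is shifted by one, and our computations of $E_2$ and the parity arguments for degeneration apply unchanged. For $g=7$, the support $\{\De_1\}$ gives $t^{13}Q_4$. For $g=8$, the supports $\{\De_2\}$, $\{\De_1,\De_2\}$ and $\{J^\pm\}$ together give $t\,(t^{14}+5t^{22}+t^{24}+t^{26})Q_3$.

By Theorem \ref{thm:franke}, $P_g$ is the sum of these contributions and those in Table \ref{tab:connected}. This gives the stated formulas.
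\end{proof}

\begin{rmk}
There are two independent checks. Table \ref{tab:betti} gives the Euler characteristics $9$, $18$, $46$, $104$, $200$, in agreement with Ta\"ibi's values in \cite{HT18}. For the support consisting of characters, the summands of $W$ with $j=0$ give classes in degrees $15,20$ for $g=5$, in degree $30$ for $g=6$, and in degrees $28,33,37,42$ for $g=7$. These are the degrees of the top weight classes in \cite{BBCMMW}. The denominator of \eqref{eqn:Q} reflects the tensor algebra of \cite[\S1]{BCGP}.
\end{rmk}

\begin{rmk}
In genus $9$ the cusp form of weight $18$ appears. Its $L$-function vanishes at the center, so Lemma \ref{lem:rankone} fails and the argument would have to be modified.
\end{rmk}

\end{document}
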